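\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Ac}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\ima}{Im}
\DeclareMathOperator{\rea}{Re}

\title[Self-similar blow-up for fourth-order NLS]{Self-similar blow-up for the focusing fourth-order nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

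\begin{document}

\begin{abstract}
We study singularity formation for
\[
i\partial_tu-\Delta^2u+\mu\Delta u=-|u|^\alpha u,\quad (t,x)\in\R\times\R^N,
\]
in any dimension $N\ge1$, when $\gamma_c=\frac N2-\frac4\alpha$ is positive and small. For $\mu=0$ we construct radial self-similar solutions of zero energy, whose existence was conjectured by Baruch and Fibich. Their collapse speed $b$ obeys the law $\gamma_c=e^{-(\pi/2+o(1))/b}$. For every $\mu\in\R$ we then obtain a manifold of finite codimension in $H^2$ whose elements blow up with this profile, at exactly the self-similar rate. The proof is topological and needs neither uniqueness nor nondegeneracy of ground states.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

This paper concerns the focusing fourth-order nonlinear Schr\"odinger equation
\begin{equation}\label{4NLS}
i\partial_tu-\Delta^2u+\mu\Delta u=-|u|^\alpha u,\qquad u(0)=u_0\in H^2(\R^N),
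\end{equation}
where $N\ge1$, $\mu\in\R$ and $\frac8N<\alpha<\alpha^*$. Here $\alpha^*=\frac8{N-4}$ if $N\ge5$, and $\alpha^*=\infty$ otherwise. The model goes back to work of Karpman \cite{Karpman} on higher-order dispersion.

The problem is locally well-posed, and a solution continues as long as its $H^2$ norm stays bounded; see \cite[Proposition 4.1]{Pausader} and \cite[Lemma 3.3]{Dinh}. Only local in time Strichartz estimates are needed for this, so the sign of $\mu$ plays no role. Solutions conserve
\[
M(u)=\|u\|_{L^2}^2,\qquad E_\mu(u)=\frac12\|\Delta u\|_{L^2}^2+\frac\mu2\|\nabla u\|_{L^2}^2-\frac1{\alpha+2}\|u\|_{L^{\alpha+2}}^{\alpha+2}.
\]
For $\mu=0$ the scaling $u\mapsto\lambda^{4/\alpha}u(\lambda^4t,\lambda x)$ preserves the equation and the $\dot H^{\gamma_c}$ norm, where
\[
\gamma_c:=\frac N2-\frac4\alpha\in(0,2).
\]

Singular solutions were observed numerically by Fibich-Ilan-Papanicolaou \cite{FIP}, and their existence was proved by Boulenger-Lenzmann \cite{BL}; see also \cite{BCGJ}, and \cite{LD} for the mass-critical power. Following \cite{BL} and Guo \cite{Guo}, Dinh obtained the dichotomy below. In it, $\sigma_c=\frac{2-\gamma_c}{\gamma_c}$ and $Q$ is a ground state of
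\begin{equation}\label{ell}
\Delta^2Q+Q=|Q|^\alpha Q.
\end{equation}

\begin{theorem}[\cite{Dinh}]\label{theo-Dinh}
Let $N\ge2$, $\mu\ge0$, and let $u_0\in H^2$ be radial with $E_\mu(u_0)M(u_0)^{\sigma_c}<E_0(Q)M(Q)^{\sigma_c}$. If $\|\Delta u_0\|_{L^2}\|u_0\|_{L^2}^{\sigma_c}<\|\Delta Q\|_{L^2}\|Q\|_{L^2}^{\sigma_c}$, the solution scatters. If the opposite inequality holds and $\alpha\le8$, it blows up in finite time.
\end{theorem}

Inui-Komada-Nishimura \cite{IKN} removed the symmetry assumption from the scattering statement when $\gamma_c\ge\frac12$. The blow-up results rest on virial arguments, which show that a singularity occurs without describing it.

A description was proposed by Baruch-Fibich \cite{BF} on the basis of asymptotics and simulations (see also \cite{BFM}). For $\mu=0$ and $b>0$, the function
\begin{equation}\label{SS}
\lambda(t)^{-\frac4\alpha-\frac ib}P\Big(\frac x{\lambda(t)}\Big),\qquad\lambda(t)=\big(4b(T-t)\big)^{1/4},
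\end{equation}
solves the equation in \eqref{4NLS} exactly when
\begin{equation}\label{profile}
\Delta^2P+P-ib\Big(\frac4\alpha P+x\cdot\nabla P\Big)=|P|^\alpha P.
\end{equation}
They conjectured that \eqref{profile} has a radial solution of zero energy for some $b>0$, and that peak-type $H^2$ solutions collapse like \eqref{SS}. To our knowledge, no such profile has been constructed for any $N$ or $\alpha$. Our first result provides one in every dimension. Throughout the paper,
\[
\sigma:=\frac1{20N}.
\]

\begin{theorem}\label{theo-prof}
Let $N\ge1$. There is $\gamma_0\in(0,\frac\sigma2]$ such that, whenever $0<\gamma_c<\gamma_0$, there exist $b>0$ and a radial solution $P\in C^4\cap\dot H^\sigma\cap\dot H^4$ of \eqref{profile} with
\begin{equation}\label{tail}
E_0(P)=0,\qquad\lim_{r\to\infty}r^{\frac4\alpha+\frac ib}P(r)=c_\infty\in\mathbb C\setminus\{0\}.
\end{equation}
As $\alpha\searrow\frac8N$, we have
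\begin{equation}\label{law}
b\,\log\frac1{\gamma_c}\longrightarrow\frac\pi2,
\end{equation}
and, along subsequences, $P$ converges uniformly to a nonzero real radial $H^2$ solution of \eqref{ell} with $\alpha=\frac8N$.
\end{theorem}

By \eqref{tail}, $P$ has infinite mass. Our second result shows that it nevertheless governs the blow-up of $H^2$ solutions, with or without second-order dispersion.

\begin{theorem}\label{theo-blup}
Let $N\ge1$, $\mu\in\R$, and let $\alpha,b,P$ be as in Theorem \ref{theo-prof}. For every sufficiently small $T>0$ there is a nonempty Lipschitz submanifold $\mathcal M\subset H^2(\R^N)$ of finite codimension with the following property. If $u_0\in\mathcal M$, the solution to \eqref{4NLS} blows up at time $T$ and, with $\lambda(t)$ as in \eqref{SS},
\[
u(t,x)=\lambda(t)^{-\frac4\alpha-\frac ib}\big(P+\eps(t)\big)\Big(\frac x{\lambda(t)}\Big),\qquad\lim_{t\nearrow T}\|\eps(t)\|_{\dot H^\sigma\cap\dot H^2}=0.
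\]
In particular,
\[
\lim_{t\nearrow T}\big(4b(T-t)\big)^{\frac{2-\gamma_c}4}\|\Delta u(t)\|_{L^2}=\|\Delta P\|_{L^2}.
\]
\end{theorem}

\begin{remark}
No symmetry is imposed on the data in $\mathcal M$. The case $N=1$, where $\alpha>8$, lies outside Theorem \ref{theo-Dinh}. Since $P\notin L^{N\alpha/4}$, Fatou's lemma shows that the critical norms $\|u(t)\|_{L^{N\alpha/4}}$ and $\|u(t)\|_{\dot H^{\gamma_c}}$ tend to infinity.
\end{remark}

\begin{remark}
The conjectures of \cite{BF} cover all $0<\gamma_c<2$, and they also assert uniqueness and universality of the profile. We prove existence only for small $\gamma_c$. We do not show that the blow-up set contains an open set, nor that the limits in Theorem \ref{theo-prof} are ground states.
\end{remark}

\begin{remark}
The closest results concern the second-order NLS. For small $\gamma_c$, Merle-Rapha\"el-Szeftel \cite{MRS} proved stable blow-up at the self-similar rate. Bahri-Martel-Rapha\"el \cite{BMR} constructed exact profiles, for which \eqref{law} holds with $\pi$ in place of $\frac\pi2$; see also \cite{KL,SS}. Li \cite{Li} proved their finite codimensional stability. Computer-assisted constructions for the cubic equation in $\R^3$ are given in \cite{DS,DF}.

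Two features of the second-order problem are missing here. First, the construction in \cite{BMR} starts from a positive nondegenerate ground state. Solutions of \eqref{ell} change sign, and no nondegeneracy theorem covering all dimensions is available to us. Second, a solution of a second-order profile equation that emits no radiation vanishes identically. Equation \eqref{profile} has an additional decaying mode at infinity, so the presence of radiation needs a proof.
\end{remark}

The argument has four steps. We normalize $u(0)=1$ and put a \emph{complex} factor $\nu$ in front of the nonlinearity in \eqref{profile}. The goal is then to make $\nu$ real.

\noindent{\bf Step 1. Oscillation analysis.} For $b=0$ we single out the solutions whose potential $\nu|u|^\alpha$ exceeds $1$ only in a ball. A reflection argument shows that their successive extrema decrease in modulus. This makes the class isolated along a homotopy to a linear problem, so it has nonzero Leray-Schauder degree.

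\noindent{\bf Step 2. Mass flux.} The degree persists for small $b$ and $\gamma_c$. The sign of $\ima\nu$ compares the growth of the rescaled mass with the flux radiated to infinity, a balance familiar from \cite{SS,BMR}. We find $\ima\nu>0$ when $b\ll\gamma_c$.

\noindent{\bf Step 3. Tunnelling.} The tail of a \emph{real} solution of \eqref{ell} contains two conjugate modes of equal size. For $b>0$, one of them reaches a turning point and becomes radiation. Hence $\ima\nu<0$ when $\gamma_c=0$, and $\nu$ is real for an intermediate $b$. The same analysis gives \eqref{law}.

\noindent{\bf Step 4. Renormalization.} The profile is a fixed point of a map on $\dot H^\sigma$ whose derivative is a contraction plus a compact operator. Its stable manifold meets $H^2$.

Section \ref{S2} collects the linear estimates. Step 1 is carried out in Section \ref{S3}. Theorem \ref{theo-prof} is proved in Section \ref{S4}, and Theorem \ref{theo-blup} in Section \ref{S5}.

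\section{Linear estimates}\label{S2}

We treat $s=\gamma_c\in[0,\frac\sigma2]$ as a parameter and write
\[
\alpha=\frac8{N-2s},\qquad F(u)=|u|^\alpha u,\qquad\Lambda=\frac N2+x\cdot\nabla,\qquad r=|x|.
\]
When $N=1$, radial means even.

\subsection{Resolvent estimates}
Let $Z_a$ be the space of radial complex functions with norm $\|\jx^af\|_{L^\infty}$. Put
\[
Y:=Z_{\frac N2-2\sigma}\cap C(\R^N),\qquad Z:=Z_{\frac N2+3+\frac1{20}}.
\]
We have $(\frac N2-2\sigma)(1+\frac8N)\ge\frac N2+3+\frac1{10}$. Hence $(s,u)\mapsto F(u)$ is continuous from $[0,\frac\sigma2]\times Y$ to $Z$, uniformly on bounded sets. Also $|u|^\alpha\in Z_3$ for $u\in Y$.

Let
\[
G:=(\Delta^2+1)^{-1}=\tfrac1{2i}\big[(-\Delta-i)^{-1}-(-\Delta+i)^{-1}\big].
\]
Its kernel is real, is positive near the origin, and satisfies $e^{|x|/2}\nabla^jG\in L^1$ for $j\le3$. Thus $\nabla^jG$ preserves polynomially weighted $L^\infty$ bounds for $j\le3$, and $G$ gains four derivatives in polynomially weighted $L^2$ spaces.

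\begin{lemma}\label{lem-res}
Let $0\le b\le1$ and $0\le s\le\frac\sigma2$. There are linear operators $\Rc_{b,s}:Z\to Y$, with $\Rc_{0,s}=G$, such that $u=\Rc_{b,s}f$ solves
\[
\Delta^2u+u-ib(\Lambda-s)u=f.
\]
If $\|f\|_Z\le1$, then $u=u^\sharp+u^\flat$, where
\begin{equation}\label{res-est}
\|\jx u^\sharp\|_{H^4}+\|u\|_{C^1(B_1)}\le C,\qquad\|u^\flat\|_{\dot H^\sigma\cap\dot H^4}\le Cb^2,\qquad\|u-Gf\|_Y\le Cb,
\end{equation}
and $C=C(N)$. The map $(b,s,f)\mapsto\Rc_{b,s}f\in Y$ is continuous and sends bounded sets to precompact sets.
\end{lemma}

\begin{proof}
Let $b>0$ and $B=ib(\Lambda-s)$. The flow of $\partial_tw=-i(\Delta^2+1-B)w$ is
\[
S(t)g(x)=e^{-it-\frac{4bt}\alpha}\Big(e^{-i\frac{1-e^{-4bt}}{4b}\Delta^2}g\Big)(e^{-bt}x),\qquad\|S(t)g\|_{\dot H^k}=e^{-b(k-s)t}\|g\|_{\dot H^k}.
\]
Define
\[
u^\sharp=G\big(1+BG+(BG)^2\big)f,\qquad g=(BG)^3f,\qquad u^\flat=i\int_0^\infty S(t)g\,dt.
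\]
Then $(\Delta^2+1-B)u^\sharp=f-g$ and $(\Delta^2+1-B)u^\flat=g$.

Each factor $BG$ gains a factor $b$ and three $L^2$ derivatives, and it loses one power of $\jx$. Since $\jx^3f\in L^2$, we obtain the bound on $u^\sharp$ in $H^4$, together with
\[
|u^\sharp-Gf|+|\nabla(u^\sharp-Gf)|\le Cb\jx^{-\frac N2-1},\qquad\|g\|_{H^9}+\|g\|_{L^\infty}\le Cb^3.
\]
As $\sigma-s\ge\frac\sigma2$, it follows that $\|u^\flat\|_{\dot H^\sigma\cap\dot H^9}\le Cb^2$. The equation for $u^\flat$ then gives $\|x\cdot\nabla u^\flat\|_{\dot H^\sigma}\le Cb$.

Integrating $\partial_r(r^{N-2\sigma}|u^\flat|^2)$ and using Hardy's inequality, we get
\[
r^{N-2\sigma}|u^\flat(r)|^2\le C\big\||x|^{-\sigma}u^\flat\big\|_{L^2}^2+C\big\||x|^{-\sigma}x\cdot\nabla u^\flat\big\|_{L^2}^2\le Cb^2.
\]
Interior elliptic estimates give $\|u^\flat\|_{C^1(B_\rho)}\le C_\rho b^2$ for every $\rho$. This proves \eqref{res-est}.

It also shows that $u$ is bounded in $Z_{N/2-\sigma}$ and in $C^1_{\rm loc}$, which gives precompactness in $Y$. Continuity at $b=0$ follows from \eqref{res-est}. For $b>0$, dominated convergence gives continuity in $\dot H^\sigma$, and precompactness upgrades this to $Y$.
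\end{proof}

\subsection{Strichartz estimates}
Let $H_\mu=\Delta^2-\mu\Delta$, $I=[-1,-\frac1{16}]$, and
\[
p=\alpha+2,\qquad\beta=\frac N4\Big(1-\frac2p\Big)=\frac N{N+4-2s},\qquad\frac2k=\beta-\frac\sigma2,\qquad\frac2l=\beta+\frac\sigma2.
\]
Note that $2<k,l<\infty$. We set $X=\dot H^\sigma$, $\Xc=L^k(I,L^p)$, $\Yc=L^{l'}(I,L^{p'})$, and
\[
\Dc_\mu f(t)=i\int_{-1}^te^{-i(t-t')H_\mu}f(t')\,dt',\qquad\Ic_\mu f=i\int_Ie^{itH_\mu}f(t)\,dt.
\]

\begin{lemma}\label{lem-str}
Uniformly for $|\mu|\le1$,
\[
\|e^{-itH_\mu}g\|_\Xc\lesssim\|g\|_X,\qquad\|\Ic_\mu f\|_X+\|\Dc_\mu f\|_{\Xc\cap C(I,X)}\lesssim\|f\|_\Yc.
\]
The operators $\Ic_\mu$ and $\Dc_\mu$ depend strongly continuously on $\mu$. For any interval $J\subset I$,
\begin{equation}\label{holder}
\||u|^\alpha v\|_{L^{l'}(J,L^{p'})}\le|J|^{\frac\alpha4(\sigma-s)}\|u\|_{L^k(J,L^p)}^\alpha\|v\|_{L^k(J,L^p)}.
\end{equation}
\end{lemma}

\begin{proof}
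Let $0<|t|\le1$. The kernel of $e^{-itH_\mu}$ localized at dyadic frequency $K$ is $O(K^N(1+|t|K^4)^{-N/2})$. For large $K$ this follows by stationary phase, because the Hessian of $|\xi|^4+\mu K^{-2}|\xi|^2$ is uniformly nondegenerate on annuli. For bounded $K$ it is trivial.

We interpolate with $L^2$ and sum over $K$. For $|\eta|\le\sigma<2\beta$ this gives
\[
\big\||\nabla|^{2\eta}e^{-itH_\mu}\big\|_{L^{p'}\to L^p}\lesssim\sum_KK^{2\eta+4\beta}(1+|t|K^4)^{-2\beta}\lesssim|t|^{-\beta-\frac\eta2}.
\]
Now use the Hardy-Littlewood-Sobolev inequality. The cases $\eta=\mp\sigma$ and a $TT^*$ argument give the estimates involving $X$. The case $\eta=0$ gives the bound $\Dc_\mu:\Yc\to\Xc$, since $\frac1k+\frac1l=\beta$.

Strong continuity follows by density. Finally, \eqref{holder} is H\"older's inequality, because $\frac1{l'}-\frac{\alpha+1}k=\frac\alpha4(\sigma-s)$.
\end{proof}

\section{Stationary theory}\label{S3}

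In this section $\alpha=\frac8N$. Fix $R_0>0$ such that the kernel of $G$ is positive on $B_{2R_0}$, and let $\phi$ be the indicator function of $B_{R_0}$. For $\theta\in[0,1]$ and $u\in Y$ define
\[
V_\theta(u)=(1-\theta)|u|^\alpha+\theta\phi,\qquad\Psi_\theta(u)=\frac{G(V_\theta(u)u)}{G(V_\theta(u)u)(0)},
\]
whenever the denominator is not zero. If $\nu^{-1}$ denotes this denominator, a fixed point of $\Psi_\theta$ solves
\begin{equation}\label{stat}
\Delta^2u+qu=0,\qquad q:=1-\nu V_\theta(u),\qquad u(0)=1.
\end{equation}
Multiplying by $\bar u$ gives $\|\Delta u\|_{L^2}^2+\|u\|_{L^2}^2=\nu\int V_\theta(u)|u|^2$. In particular $\nu>0$.

\begin{definition}
We denote by $\Cc_\theta$ the set of real fixed points of $\Psi_\theta$ for which there is $r_0\ge0$ such that
\begin{equation}\label{sign}
q\le0\ \text{ on }[0,r_0),\qquad q\ge0\ \text{ on }(r_0,\infty),
\end{equation}
and $u>0$ on $[0,r_0)$.
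\end{definition}

\subsection{Oscillation analysis}
We begin with a linear statement in the spirit of Leighton-Nehari \cite{LN}.

\begin{lemma}\label{lem-lin}
Let $q$ be real, with $1-q\in Z_3$, and satisfy \eqref{sign}. Let $f\in Y$ be a nonzero real solution of $\Delta^2f+qf=0$, and put $g=\Delta f$.
\begin{enumerate}
\item For $r\ge r_0$,
\[
W(r):=r^{N-1}(fg'-f'g)=\int_r^\infty(g^2+qf^2)\rho^{N-1}d\rho>0.
\]
In particular $r_0>0$, and the zeros of $f$ in $[r_0,\infty)$ are simple.
\item If $r\ge r_0$, $f(r)>0$ and $f'(r)\ge0$, then $g(r)<0$.
\item If $r_1\ge r_0$ and $f(r_1)=0<f'(r_1)$, then $f$ has exactly one critical point $r_2$ in the nodal interval starting at $r_1$. Moreover $g<0<g'$ on $[r_1,r_2]$.
\item $f(0)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $f=G((1-q)f)$, the function $f$ is $C^3$, and its derivatives up to order three are $O(r^{-N/2-2})$. Differentiating $W$ gives the identity in (1). The integral is positive because $q>0$ for large $r$ and, by ODE uniqueness, $f$ vanishes on no interval. Since $W(0)=0$, we get $r_0>0$.

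By (1), $g/f$ is increasing on intervals in $[r_0,\infty)$ where $f\ne0$. Suppose $g(r)\ge0$ in (2). Then $g\ge0$ and $f'\ge0$ persist as long as $f>0$. Hence $f\ge f(r)$ on $[r,\infty)$, which contradicts the decay of $f$.

In (3), a critical point exists because $f$ decays. By (2), every critical point in the nodal interval is a strict local maximum, so there is only one. We have $g(r_1)<0$ by (1), and $g<0$ on $(r_1,r_2]$ by (2). Also $g'(r_2)>0$ by (1). As $(r^{N-1}g')'=-r^{N-1}qf\le0$, we get $g'>0$ on $[r_1,r_2]$.

Finally, suppose $f(0)=0$. Then $g(0)\ne0$ by uniqueness for the regular radial initial value problem, say $g(0)>0$. On $[0,r_0)$ we have $\Delta f=g$ and $\Delta g=|q|f$. Hence $f$, $f'$ and $g$ are positive at $r_0$, contrary to (2).
\end{proof}

The next lemma is the key to this section. Its proof uses the value of the solution as the independent variable, a familiar device for autonomous fourth-order equations \cite{PT}.

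\begin{lemma}\label{lem-hump}
Let $u\in\Cc_\theta$, let $v=\Delta u$, and let $r_1\le\infty$ be the first zero of $u$. Then $0<r_0<r_1$, $v(0)<0$, $v'\ge0$ on $[0,r_0]$, $u'<0$ on $(0,r_1)$, and
\begin{equation}\label{hump}
\sup_{r\ge r_1}|u(r)|<u(r_0).
\end{equation}
In particular $|u|\le1$ and $\nu>1$.
\end{lemma}

\begin{proof}
On $[0,r_0)$ we have $\Delta v=-qu\ge0$, so $v'\ge0$ on $[0,r_0]$. If $u(r_0)=0$, then Lemma \ref{lem-lin}(3) applied to $-u$ gives $v'(r_0)<0$. Hence $r_0<r_1$.

No point of $[0,r_1)$ satisfies both $u'\ge0$ and $v\ge0$. On $[r_0,r_1)$ this is Lemma \ref{lem-lin}(2). If it happened before $r_0$, both inequalities would persist up to $r_0$. It follows that $v(0)<0$, so $u'<0$ near $0$. At a first zero of $u'$ in $(0,r_1)$ we would have $v=u''\ge0$. Thus $u'<0$ on $(0,r_1)$.

We turn to \eqref{hump}. Let $z$ be any zero of $u$, and let $a_+$ be the next critical point. Let $a_-=r_0$ if $z=r_1$; otherwise let $a_-$ be the preceding critical point. By Lemma \ref{lem-lin}(3) and induction, it suffices to show that $|u(a_+)|<|u(a_-)|$.

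Suppose the contrary. Changing the sign of $u$ if necessary, we assume that $u$ decreases on $[a_-,a_+]$. Put
\[
J=-r^{N-1}v',\qquad\text{so that}\qquad J'=r^{N-1}qu.
\]
By Lemma \ref{lem-lin}(3), $v>0$ and $J>0$ on $[z,a_+]$. Let $a\in[a_-,z)$ be minimal such that $J>0$ on $(a,z]$. On $[a,z]$ the function $v$ decreases, so it is positive. Therefore $r^{N-1}u'$ increases on $[a,a_+]$, and
\begin{equation}\label{slope}
|u'|\ge|u'(z)|\ \text{ on }[a,z],\qquad|u'|\le|u'(z)|\ \text{ on }[z,a_+].
\end{equation}
Since $u(a)\le|u(a_+)|$, for $0\le y<u(a)$ we can define $\rho_-(y)\le z\le\rho_+(y)$ in $[a,a_+]$ by $u(\rho_\pm)=\mp y$. As $\phi$ is nonincreasing, $0\le q(\rho_-)\le q(\rho_+)$. By \eqref{slope},
\[
J(z)-J(a)=\int_0^{u(a)}\frac{\rho_-^{N-1}q(\rho_-)\,y}{|u'(\rho_-)|}\,dy\le\int_0^{u(a)}\frac{\rho_+^{N-1}q(\rho_+)\,y}{|u'(\rho_+)|}\,dy\le J(z)-J(a_+).
\]
Hence $J(a)>0$, and so $a=a_-$. We conclude that $v'(a_-)<0$ and, by \eqref{slope}, that $u'(a_-)\ne0$. The first fact excludes $a_-=r_0$, and the second excludes a critical point. This proves \eqref{hump}.

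Finally, $|u|\le1$ gives $V_\theta(u)\le1$. The identity after \eqref{stat} then gives $\nu>1$.
\end{proof}

\subsection{Compactness and degree}
Let $\Sigma=\{(\theta,u):\theta\in[0,1],\ u\in\Cc_\theta\}$.

\begin{lemma}\label{lem-open}
Let $(\theta,u)\in\Sigma$. If $u_n$ is a fixed point of $\Psi_{\theta_n}$ and $(\theta_n,u_n)\to(\theta,u)$ in $[0,1]\times Y$, then $u_n\in\Cc_{\theta_n}$ for large $n$.
\end{lemma}

\begin{proof}
We have $\nu_n\to\nu$ and $u_n\to u$ in $C^3$. Choose $r_0<r_*<r_{**}<r_1$ with $u(r_{**})>\sup_{r\ge r_1}|u|$. Then $q(r_*)>0$. For $\theta<1$ this holds because $q$ is strictly increasing on $[0,r_1)$. For $\theta=1$ it holds because $r_0=R_0$.

By Lemma \ref{lem-hump}, $u'/r$ is negative on $[0,r_{**}]$. So for large $n$, the function $|u_n|$ is positive and decreasing on $[0,r_{**}]$, and it is smaller than $|u_n(r_*)|$ beyond. Hence $q_n$ is nondecreasing on $[0,r_*]$ and positive on $[r_*,\infty)$. Thus \eqref{sign} holds for $q_n$, with a radius at most $r_*$.

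The function $\ima u_n$ solves $\Delta^2f+q_nf=0$ and vanishes at $0$. It is therefore zero by Lemma \ref{lem-lin}(4). So $u_n$ is real, and it is positive on $[0,r_*]$.
\end{proof}

\begin{lemma}\label{lem-comp}
The set $\Sigma$ is compact in $[0,1]\times Y$, and $\nu$ is bounded on it.
\end{lemma}

\begin{proof}
{\bf Bound on $\nu$.} Suppose that $\nu_n\to\infty$ and $\theta_n\to\theta$. By elliptic estimates, a subsequence of $u_n(\nu_n^{-1/4}x)$ converges in $C^3_{\rm loc}$ to a radial $U$ with
\[
\Delta^2U=\big((1-\theta)|U|^\alpha+\theta\big)U,\qquad|U|\le U(0)=1.
\]
Where $u_n<0$ we have $V_{\theta_n}(u_n)\le\nu_n^{-1}$. Hence $U\ge0$.

If $\theta>0$, testing $\Delta^2U\ge\theta U$ against $e^{-\langle x/R\rangle}$ with $R$ large gives a contradiction.

Let $\theta=0$. Then $r^{N-1}(\Delta U)'\ge c>0$ for $r\ge1$. Since $U$ is bounded, $\Delta U$ increases to $0$. This is impossible if $N\le2$. If $N=3,4$, it gives $-\Delta U\ge c'r^{2-N}$, which makes $U$ unbounded. If $N\ge5$, then $U$ is superharmonic, hence positive. But by Lin \cite[Theorem 1.4]{Lin}, the equation $\Delta^2U=U^m$ has no positive solution on $\R^N$ when $1<m<\frac{N+4}{N-4}$.

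Thus $\nu\le C$. Consequently $u=\nu G(V_\theta(u)u)$ is bounded in $C^3$.

{\bf Bound on $r_0$.} Let $\Pi=\nu(1-\theta)\int|u|^{\alpha+2}$. Multiplying \eqref{stat} by $u$ and by $\Lambda u$ gives
\[
\|\Delta u\|_{L^2}^2+\|u\|_{L^2}^2=\Pi+O(1),\qquad2\|\Delta u\|_{L^2}^2=\frac{N\alpha}{2(\alpha+2)}\Pi+O(1).
\]
Hence $\|u\|_{L^2}^2\le C(1+\|\Delta u\|_{L^2}^2)$.

On $[0,r_0]$ the function $v=\Delta u$ is bounded and changes sign at most once. Since $r^{N-1}v=(r^{N-1}u')'$, we get $\int_{B_{r_0}}v^2\le Cr_0^{N-1}$. Outside, $\int_{|x|>r_0}v^2\le CW(r_0)\le Cr_0^{N-1}$. On the other hand, $u^\alpha\ge\nu^{-1}$ for $R_0<r<r_0$. Therefore
\[
r_0^N-R_0^N\le C\|u\|_{L^2}^2\le C(1+r_0^{N-1}).
\]
So $r_0$ and $\|u\|_{H^2}$ are bounded. By \eqref{stat}, so is $\|u\|_{H^4}$.

{\bf Conclusion.} We claim that $u(r)\to0$ as $r\to\infty$, uniformly on $\Sigma$. For $N\ge2$ this is the radial Sobolev inequality \cite{Strauss}. For $N=1$, the function $W$ is decreasing on $[r_0,\infty)$ and $\int_{r_0}^\infty W\le C\|u\|_{H^3}^2$. Hence $\|u''\|_{L^2(r,\infty)}^2\le C/(r-r_0)$, and the claim follows by interpolation with the $L^2$ bound.

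For $\rho>R_0$, the equation $u=\nu G(V_\theta(u)u)$ gives
\[
\|u\|_Y\le C_\rho+C\sup_{r\ge\rho}|u|^\alpha\,\|u\|_Y.
\]
Taking $\rho$ large shows that $\Sigma$ is bounded. It is then precompact, since $G:Z\to Y$ is compact.

A limit point is a real fixed point satisfying \eqref{sign}, and it is nonnegative and nonincreasing on $[0,r_0]$. It cannot vanish on an interval, so it is positive on $[0,r_0)$. Thus $\Sigma$ is closed.
\end{proof}

We regard $Y$ as a real Banach space. We use the invariance of the Leray-Schauder degree under compact homotopies on varying open sets \cite{Deimling}.

\begin{proposition}\label{prop-deg}
There is a bounded open set $\Oc\subset Y$ with the following properties. On $\overline\Oc$ the real part of $G(F(u))(0)$ is bounded below by a positive constant. The fixed points of $\Psi_0$ in $\overline\Oc$ are exactly the elements of $\Cc_0$, and they lie in $\Oc$. Moreover,
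\[
\deg({\rm Id}-\Psi_0,\Oc,0)\ne0.
\]
\end{proposition}

\begin{proof}
By Lemmas \ref{lem-open} and \ref{lem-comp}, $\Sigma$ has a bounded open neighbourhood in $[0,1]\times Y$ whose closure contains no other fixed points. We may also assume that the real part of the denominator of $\Psi_\theta$ is bounded below by a positive constant there. Let $\Oc$ be the slice of this neighbourhood at $\theta=0$. It suffices to compute the degree at $\theta=1$.

Let $Kh=G(\phi h)$. On radial functions in $L^2(B_{R_0})$, the operator $K$ is compact and self-adjoint, has norm less than $1$, and has a positive kernel. By the Perron-Frobenius theorem its top eigenvalue $\nu_1^{-1}$ is simple. Its eigenfunction $e$, normalized by $e(0)=1$, is the only one that is positive on $B_{R_0}$. Hence $\Cc_1=\{e\}$.

We have
\[
\Psi_1'(e)h=\nu_1Kh-\nu_1(Kh)(0)\,e.
\]
If $h=\Psi_1'(e)h$, then $(1-\nu_1K)^2h=0$, so $h\in\mathbb Ce$ by simplicity. Since $\Psi_1'(e)$ vanishes on $\mathbb Ce$, we get $h=0$. Thus $e$ is a nondegenerate fixed point, and the degree is $\pm1$.
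\end{proof}

\section{Self-similar profiles}\label{S4}

For $u\in\overline\Oc$ define
\[
\nu=\nu(b,s,u):=\frac1{(\Rc_{b,s}F(u))(0)},\qquad\Gamma_{b,s}(u):=\nu\,\Rc_{b,s}F(u).
\]
By Lemma \ref{lem-res}, $\Gamma_{b,s}\to\Psi_0$ uniformly on $\overline\Oc$ as $(b,s)\to(0,0)$. So there is $\eps_0>0$ such that, for $0\le b,s\le\eps_0$, the maps $\Gamma_{b,s}$ form a compact homotopy without fixed points on $\partial\Oc$. For these parameters $\nu$ is bounded and $\rea\nu>0$. By Proposition \ref{prop-deg},
\begin{equation}\label{deg}
\deg({\rm Id}-\Gamma_{b,s},\Oc,0)\ne0.
\end{equation}
As $(b,s)\to(0,0)$, the fixed points converge along subsequences in $Y$ to elements of $\Cc_0$. Every fixed point satisfies the bounds on $u^\sharp$, $u^\flat$ and $\|u\|_{C^1(B_1)}$ in \eqref{res-est}, and it solves
\begin{equation}\label{nu-eq}
\Delta^2u+u-ib(\Lambda-s)u=\nu|u|^\alpha u,\qquad u(0)=1.
\end{equation}

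\subsection{Mass flux}

\begin{lemma}\label{lem-flux}
Let $0<b\le\eps_0$, $0\le s\le\eps_0$, and let $u$ be a fixed point of $\Gamma_{b,s}$. There are constants $c_0,C>0$, independent of $b,s,u$, such that the following hold.
\begin{enumerate}
\item If $s=0$, then $\ima\nu\le0$.
\item If $b\le c_0s$, then $\ima\nu>0$.
\item If $\nu$ is real, then
\[
\ell^2:=\limsup_{R\to\infty}R^{-2s}\int_{R<|x|<2R}|u|^2\le Cs,
\]
and for $r\ge1$,
\begin{equation}\label{flux}
bs\le Cr^{N-1}(1+br)\sum_{j\le3}|\partial_r^ju(r)|^2.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth nonincreasing function $\psi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[3,\infty)$, with $\psi'<0$ on $[1,2]$. Let $\psi_R=\psi(|x|/R)$ and $m(R)=\int\psi_R|u|^2$. Then $m'\ge0$. Also $m(R)\ge c>0$ for $R\ge1$, because $u(0)=1$ and $u$ is bounded in $C^1(B_1)$.

Multiply \eqref{nu-eq} by $\psi_R\bar u$ and take imaginary parts. This gives
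\begin{equation}\label{mass}
\ima\nu\int\psi_R|u|^{\alpha+2}=bs\,m(R)-\frac b2Rm'(R)+\mathcal E_R,
\end{equation}
where, by \eqref{res-est} and for $R\ge1$,
\[
|\mathcal E_R|=\Big|\ima\int(2\nabla\psi_R\cdot\nabla\bar u+\bar u\Delta\psi_R)\Delta u\Big|\le\frac CR\|\Delta u\|_{L^2(|x|>R/2)}\le\frac CR.
\]
Letting $R\to\infty$ proves (1).

At $R=1/b$, the bounds \eqref{res-est} give $m(R)\le C$, $Rm'(R)\le Cb^2$ and $|\mathcal E_R|\le Cb^2$. The right-hand side of \eqref{mass} is then at least $cbs-Cb^2$, which proves (2).

Let $\nu$ be real. Then $(R^{-2s}m)'=O(b^{-1}R^{-2})$, so $m(R)\le CR^{2s}$ for $R\ge1/b$. By \eqref{mass},
\[
Rm'(R)\le CsR^{2s}+\frac C{bR},
\]
and the bound on $\ell$ follows. Finally, the same computation on $B_r$ without a cutoff gives
\[
bs\int_{B_r}|u|^2=\frac{br}2\int_{\partial B_r}|u|^2-\ima\int_{\partial B_r}\big(\bar u\,\partial_r\Delta u-\partial_r\bar u\,\Delta u\big).
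\]
This implies \eqref{flux}.
\end{proof}

\subsection{Tunnelling estimate}
We need a standard fact about slowly varying systems (compare \cite{Coppel}).

\begin{lemma}\label{lem-cone}
Let $\mathsf M(\tau)$ be a smooth matrix function on $[\tau_1,\tau_2]$. Assume that its spectrum consists of two groups, with real parts at most $a_-(\tau)$ and at least $a_+(\tau)$ respectively, where $a_-<a_+$ are continuous. Write $y=y_-+y_+$ for the corresponding spectral decomposition.

For a sequence $b\to0$, let $y$ be a nonzero solution of $y'(r)=(\mathsf M(br)+O(b))y(r)$, and put $L(\tau)=b\log|y(\tau/b)|$. Let $c>0$ be independent of $b$.
\begin{enumerate}
\item If $|y_+|\ge c|y|$ at $r=\tau_1/b$, then $|y_-|=o(|y|)$ at $r=\tau_2/b$, and
\[
L(\tau_2)\ge L(\tau_1)+\int_{\tau_1}^{\tau_2}a_+\,d\tau-o(1).
\]
\item If $|y_-|\ge c|y|$ at $r=\tau_2/b$, then
\[
L(\tau_2)\le L(\tau_1)+\int_{\tau_1}^{\tau_2}a_-\,d\tau+o(1).
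\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eps>0$ be small. For each $\tau$, the Jordan form provides an inner product in which, for nonzero $y_\pm$,
\[
\rea\langle\mathsf My_+,y_+\rangle>(a_+-\eps)|y_+|^2,\qquad\rea\langle\mathsf My_-,y_-\rangle<(a_-+\eps)|y_-|^2.
\]
These conditions are open in $\tau$ and convex in the inner product. By a partition of unity, the inner product can be chosen smooth in $\tau$. In the associated norms,
\[
|y_+|'\ge(a_+-\eps)|y_+|-C_\eps b|y|,\qquad|y_-|'\le(a_-+\eps)|y_-|+C_\eps b|y|.
\]
The ratio $\varrho=|y_-|/|y_+|$ therefore satisfies $\varrho'\le-c_1\varrho+C_\eps b(1+\varrho)^2$ with $c_1>0$. In case (1) it stays bounded, and it is $O(b)$ at $\tau_2/b$. Integrating the inequality for $|y_+|$ and letting $\eps\to0$ proves (1). Reversing $r$ gives (2).
\end{proof}

\begin{proposition}\label{prop-tun}
Let $u_n$ be fixed points of $\Gamma_{b_n,s_n}$ with $\nu_n$ real, where $b_n>0$, $s_n\ge0$ and $(b_n,s_n)\to(0,0)$. For large $n$ we have $\ell_n>0$ and $s_n>0$. Moreover,
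\[
b_n\log s_n\to-\frac\pi2.
\]
\end{proposition}

\begin{proof}
We may assume that $u_n\to u_*\in\Cc_0$ in $Y$. By \eqref{res-est}, the convergence also holds in $C^3$ on compact subsets of $(0,\infty)$. We drop the index $n$.

{\bf Step 1. The first-order system.} Let $h=r^{(N-1)/2}u$. The derivatives $h',\dots,h''''$ are bounded in $L^2(1,\infty)$, and $|h|\le Cr^{2\sigma-1/2}$. Since $|u|^\alpha\le Cr^{-3}$, equation \eqref{nu-eq} becomes, for $r\ge1$,
\[
h''''-ibr\,h'+\big(1-ib(\tfrac12-s)\big)h=\sum_{j\le2}O(r^{-2})h^{(j)}.
\]
Put
\[
\tau=br,\qquad\omega=(1+\tau)^{1/3},\qquad y=(h,\ \omega^{-1}h',\ \omega^{-2}h'',\ \omega^{-3}h''')^T.
\]
Then $y$ never vanishes, $|y|\le C$, and
\begin{equation}\label{sys}
y'=\big[\omega A(\tau)+b\omega^{-3}A_1+O(r^{-2})\big]y,
\end{equation}
where
\[
A=\begin{pmatrix}0&1&0&0\\0&0&1&0\\0&0&0&1\\-\omega^{-4}&i(1-\omega^{-3})&0&0\end{pmatrix},\qquad
A_1=\begin{pmatrix}0&0&0&0\\0&-\frac13&0&0\\0&0&-\frac23&0\\i(\frac12-s)&0&0&-1\end{pmatrix}.
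\]
The eigenvalues of $\omega A$ are $i\xi_j$, where $\xi_j$ are the roots of
\[
\xi^4+\tau\xi+1=(\xi^2-2a\xi+d)(\xi^2+2a\xi+d^{-1}).
\]
Here $4a^2=d+d^{-1}$, $a>0$, and $d\ge1$ is determined by $\tau=2a(d-d^{-1})$.

The first factor has the roots $\xi_1=a+i\kappa_1$ and $\xi_4=\bar\xi_1$. The roots $\xi_2,\xi_3$ of the second factor have imaginary parts $\pm\kappa_2$. We have
\[
\kappa_1=\tfrac12\sqrt{3d-d^{-1}},\qquad\kappa_2=\tfrac12\sqrt{(3d^{-1}-d)_+}.
\]
Thus $\kappa_1>\kappa_2$ for $\tau>0$, and $\kappa_2>0$ exactly when $\tau<\tau_*:=4\cdot3^{-3/4}$.

On $[0,\tau_*]$ the root $\xi_2$ moves in the upper half-plane from $e^{3\pi i/4}$ to the negative real axis. It satisfies $\frac d{d\tau}(\tau\xi_2+\frac14\xi_2^4+\log\xi_2)=\xi_2$. Taking imaginary parts,
\begin{equation}\label{action}
\int_0^\infty\kappa_2\,d\tau=\pi-\frac{3\pi}4=\frac\pi4.
\end{equation}
As in Lemma \ref{lem-cone}, we write $L(\tau)=b\log|y(\tau/b)|$.

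{\bf Step 2. The solution does not follow the fastest decaying mode.} For small $\tau$ the eigenvalues of $A$ are simple. Let $z_j$ be the coordinates of $y$ along the eigenvectors with first entry $1$, and let $w=(z_2,z_3,z_4)$. Then
\[
z_j'=i\xi_jz_j+O\big((b+r^{-2})|y|\big).
\]
Since $i\xi_1$ has the smallest real part, the angle $\Theta=\arctan(|w|/|z_1|)\in[0,\frac\pi2]$ satisfies $\Theta'\ge-C(b+r^{-2})$.

At $\tau=0$, the eigenvalues $i\xi_1$ and $i\xi_2$ are complex conjugates, and so are their eigenvectors. Because $u_*$ is real, $|z_1|=|z_2|$ in the limit at any fixed $r$. Hence $\Theta(r)\ge\frac\pi4-o(1)$ at any fixed $r$. Starting from a large fixed $r$, we get $\Theta(\delta/b)\ge\frac\pi8$ for every small fixed $\delta>0$. Also $L(\delta)\ge-C\delta-o(1)$, since $|y'|\le C|y|$ in this region.

Apply Lemma \ref{lem-cone}(1) with the groups $\{i\xi_1\}$ and $\{i\xi_2,i\xi_3,i\xi_4\}$, so that $a_-=-\kappa_1$ and $a_+=-\kappa_2$. At every fixed $\tau>0$, the component of $y$ along the first eigenvector is $o(|y|)$. For fixed $0<\tau<\tau'$,
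\begin{equation}\label{lower}
L(\tau')\ge L(\tau)-\int_\tau^{\tau'}\kappa_2-o(1).
\end{equation}
Taking $\tau=\delta\to0$ and using \eqref{action}, we obtain
\begin{equation}\label{lower2}
L(\tau')\ge-\frac\pi4-o(1).
\end{equation}

{\bf Step 3. The radiation zone.} We claim that, for a large fixed $\tau_0>\tau_*$,
\begin{equation}\label{rad}
|y(\tau_0/b)|\le C\ell.
\end{equation}

The matrix $A$ is a smooth function of $\omega^{-1}$, and $A=A_\infty+O(\omega^{-3})$. The eigenvalues of $A_\infty$ are the roots of $\zeta^4=i\zeta$, which we label
\[
\zeta_1=e^{5\pi i/6},\qquad\zeta_2=-i,\qquad\zeta_3=0,\qquad\zeta_4=e^{\pi i/6}.
\]
They correspond to the four modes found formally in \cite{BF}. The right and left eigenvectors are $(1,\zeta,\zeta^2,\zeta^3)^T$ and $(\zeta^3-i,\zeta^2,\zeta,1)$. The first-order shift of $\zeta_j$ caused by $A_1$ is therefore
\[
\eta_j=\frac{i(\frac12-s)-2\zeta_j^3}{4\zeta_j^3-i},\qquad\text{that is,}\qquad\eta_3=-\frac12+s,\quad\eta_j=-\frac12-\frac s3\ \ (j\ne3).
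\]

For $\tau\ge\tau_0$ we diagonalize $A+b\omega^{-4}A_1$ by a matrix that depends smoothly on $\omega^{-1}$. We again call the coordinates $z_j$, and put $w=(z_2,z_3,z_4)$. Since $(\omega^{-1})'=-\frac b3\omega^{-4}$, the system \eqref{sys} becomes
\begin{equation}\label{diag}
z_j'=\Big(i\xi_j+\frac{b\,\eta_j}{1+\tau}\Big)z_j+O\big(b\omega^{-4}|z|\big),
\end{equation}
with constants independent of large $\tau_0$. Here $\xi_2,\xi_3$ are real and $\rea(i\xi_4)=-\rea(i\xi_1)\ge2$.

By Step 2, $|z_1|\le|w|$ at $\tau_0/b$. For small $b$ this inequality persists, because of the gap in \eqref{diag}. So $|z|$ can be replaced by $|w|$ in the error term. In particular $|w|'\ge-C|w|/r$, and hence
\[
r|w(r)|^2\le C\int_r^{2r}|y|^2\le C\int_r^{2r}|h|^2+C_br^{-2/3}.
\]
Put $\tilde w=(1+\tau)^{\frac12-s}w$, with components $\tilde z_j$. It follows that $\limsup_{r\to\infty}|\tilde w|\le C\ell$, and that $S:=\sup_{\tau\ge\tau_0}|\tilde w|$ is finite.

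We now integrate \eqref{diag} from infinity, using $\int_r^\infty b\omega^{-4}dr=3\omega^{-1}$. This gives
\[
|\tilde z_3|\le C\ell+C\omega^{-1}S,\qquad|\tilde z_4|\le C\omega^{-1}S.
\]
For $j=2$, the derivative of $(1+\tau)^{\frac12+\frac s3}|z_2|$ is $O(b\omega^{-4+4s}S)$, so this quantity has a limit at infinity. The first entry of the left eigenvector for $\zeta_2$ vanishes. Therefore
\[
\omega|z_2|\le C\big(\omega^{-2}|h|+|h'|+|h''|+|h'''|\big)\in L^2(1,\infty),
\]
and the limit must be zero. Integrating from infinity gives $|\tilde z_2|\le C\omega^{-1}S$.

Altogether $S\le C\ell+C\tau_0^{-1/3}S$, which proves \eqref{rad}. Since $y\ne0$, we get $\ell>0$. By Lemma \ref{lem-flux}(3) we get $s>0$ and, using \eqref{lower2},
\begin{equation}\label{half}
\tfrac12b\log s\ge L(\tau_0)-o(1)\ge-\frac\pi4-o(1).
\end{equation}

{\bf Step 4. The upper bound.} By \eqref{flux} and \eqref{half}, for each fixed $\tau>0$,
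\begin{equation}\label{min}
L(\tau)\ge\tfrac12b\log s-o(1)\ge L(\tau_0)-o(1).
\end{equation}
Fix $0<\delta<\tau_1<\tau_*$. Choose $\tau_2\in(\tau_1,\tau_*)$ with $\int_{\tau_1}^{\tau_2}\kappa_2>\int_{\tau_2}^{\tau_*}\kappa_2$. On $[\delta,\tau_2]$ we split the spectrum according to the sign of the real part, so that $a_\pm=\pm\kappa_2$.

Suppose that $|y_+|\ge\frac12|y|$ at $\tau_1/b$ along a subsequence. Then Lemma \ref{lem-cone}(1) and \eqref{lower} give
\[
L(\tau_0)\ge L(\tau_1)+\int_{\tau_1}^{\tau_2}\kappa_2-\int_{\tau_2}^{\tau_*}\kappa_2-o(1),
\]
which contradicts \eqref{min}. Hence $|y_-|\ge\frac12|y|$ at $\tau_1/b$. By Lemma \ref{lem-cone}(2), \eqref{min} and $|y|\le C$,
\[
\tfrac12b\log s\le L(\tau_1)+o(1)\le-\int_\delta^{\tau_1}\kappa_2+o(1).
\]
Letting $\delta\to0$ and $\tau_1\to\tau_*$, and recalling \eqref{action} and \eqref{half}, completes the proof.
\end{proof}

\subsection{Existence of profiles}

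\begin{proof}[Proof of Theorem \ref{theo-prof}]
By Proposition \ref{prop-tun} there is $b_1\in(0,\eps_0]$ such that no fixed point with $s=0$ and $0<b\le b_1$ has real $\nu$. By Lemma \ref{lem-flux}(1), all these fixed points have $\ima\nu<0$. By compactness there is $\gamma_0>0$ such that $\ima\nu<0$ for all fixed points with $b=b_1$ and $0\le s<\gamma_0$.

Fix $0<s<\gamma_0$, and put $b_2=\min(c_0s,b_1/2)$. By Lemma \ref{lem-flux}(2), all fixed points with $b=b_2$ have $\ima\nu>0$. Suppose that no fixed point with $b\in[b_2,b_1]$ has real $\nu$. Then the degree of ${\rm Id}-\Gamma_{b,s}$ on
\[
\{u\in\Oc:\ \ima\nu(b,s,u)>0\}
\]
is independent of $b$. It is nonzero at $b_2$ by \eqref{deg}, and it is zero at $b_1$. This is a contradiction.

So there are $b\in(b_2,b_1)$ and a fixed point $u$ with $\nu>0$. Then $P=\nu^{1/\alpha}u$ solves \eqref{profile}. It belongs to $Y\cap\dot H^\sigma\cap\dot H^4$, and to $C^4$ by elliptic regularity.

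As $s\to0$ we have $b\to0$. Otherwise, compactness would produce a fixed point with $s=0$, $0<b\le b_1$ and real $\nu$. Thus \eqref{law} follows from Proposition \ref{prop-tun}, and the convergence of $P$ follows from that of the fixed points. Decreasing $\gamma_0$ if necessary, we also have $\ell>0$.

It remains to prove \eqref{tail}. Let $f=\Delta^2P-F(P)\in L^2$. By \eqref{profile},
\[
\big(r^{\frac4\alpha+\frac ib}P\big)'=\frac1{ib}\,r^{\frac4\alpha+\frac ib-1}f.
\]
The right-hand side is integrable on $(1,\infty)$ by the Cauchy-Schwarz inequality, because $s>0$. So $c_\infty$ exists, and it is nonzero since $\ell>0$.

Finally, let $U$ be the solution \eqref{SS}. It is continuous with values in $\dot H^\sigma\cap\dot H^4\cap L^{\alpha+2}\cap L^\infty$, and $\partial_tU=-i(\Delta^2U-F(U))$ is continuous in $L^2$. Hence
\[
\frac d{dt}E_0(U)=\rea\langle\Delta^2U-F(U),\partial_tU\rangle=0.
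\]
Since $E_0(U(t))=\lambda(t)^{2s-4}E_0(P)$, we conclude that $E_0(P)=0$.
\end{proof}

\section{Finite time blow-up}\label{S5}

We fix $\alpha,b,P$ as in Theorem \ref{theo-prof}, and let $U(t)$, $t<0$, be the solution \eqref{SS} with $T=0$. All spaces in this section are regarded as real, and they contain non-radial functions.

\subsection{The renormalization map}
Let $Df=2^{-\frac4\alpha-\frac ib}f(\cdot/2)$. Then
\[
U(t)=DU(t/16),\qquad\|D\|_{X\to X}=2^{s-\sigma}<1,\qquad H_{\mu/4}D=\tfrac1{16}DH_\mu.
\]
If $u$ solves the equation with parameter $\mu$, then $Du(t/16)$ solves it with parameter $\mu/4$.

We describe a solution on $I$ by $a=e^{-iH_\mu}u(-1)$. Thus
\begin{equation}\label{duh}
u=e^{-itH_\mu}a+\Dc_\mu F(u).
\end{equation}
We set $a_*=e^{-i\Delta^2}U(-1)$ and
\[
\Phi_\mu(a):=De^{-iH_\mu/16}u(-\tfrac1{16})=D\big(a+\Ic_\mu F(u)\big).
\]
The solution with parameter $\mu/4$ described by $\Phi_\mu(a)$ takes the value $Du(-\frac1{16})$ at $t=-1$. In particular $\Phi_0(a_*)=a_*$.

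\begin{lemma}\label{lem-ren}
For $(\mu,a)$ near $(0,a_*)$ in $\R\times X$, equation \eqref{duh} has a unique solution $u\in\Xc$, and
\begin{equation}\label{close}
\|u-U\|_{\Xc\cap C(I,X)}+\|\Phi_\mu(a)-a_*\|_X\le C\big(|\mu|+\|a-a_*\|_X\big).
\end{equation}
The map $\Phi_\mu$ is $C^1$ in $a$. As $(\mu,a)\to(0,a_*)$, its derivative $\Phi_\mu'(a)$ converges in operator norm to $\Ac:=\Phi_0'(a_*)$. The operator $\Ac-D$ is compact.
\end{lemma}

\begin{proof}
By \eqref{holder}, $F:\Xc\to\Yc$ is $C^1$. Cutting $I$ into short intervals and using Lemma \ref{lem-str}, we see that $1-\Dc_\mu F'(U)$ and $1-F'(U)\Dc_\mu$ are invertible on $\Xc$ and $\Yc$ respectively, uniformly for $|\mu|\le1$. The same argument gives uniqueness in $\Xc$.

We have $i\partial_tU=H_\mu U-F(U)+\mu\Delta U$, with $\Delta U\in C(I,X)$. Also
\[
\|(e^{itH_\mu}-e^{itH_0})U(t)\|_X\le C|\mu|.
\]
So $U$ solves \eqref{duh} with $a=a_*$, up to an error $O(\mu)$ in $\Xc\cap C(I,X)$. The inverse function theorem, applied with constants uniform in $\mu$, gives existence, \eqref{close} and the $C^1$ dependence.

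Differentiating \eqref{duh} and using $F'(u)\to F'(U)$, we find
\[
\Phi_\mu'(a)=D+D\,\Ic_\mu\big(1-F'(U)\Dc_\mu\big)^{-1}B_\mu+o(1),\qquad B_\mu:=F'(U)e^{-itH_\mu},
\]
in operator norm.

Let $\mu_n\to0$ and $g_n\rightharpoonup g$ in $X$. For each $t$, we have $e^{-itH_{\mu_n}}g_n\rightharpoonup e^{-itH_0}g$ in $X$. So the convergence is strong and bounded in $L^2(B_R)$, for every $R$. The function $F'(U)$ is bounded, and its norm in $L^\infty(I,L^{p/\alpha}(|x|>R))$ tends to $0$ as $R\to\infty$. Since $p'<2$, dominated convergence and Lemma \ref{lem-str} give $B_{\mu_n}g_n\to B_0g$ in $\Yc$.

Hence $B_0:X\to\Yc$ is compact, and $B_\mu\to B_0$ in norm. The operators $\Ic_\mu(1-F'(U)\Dc_\mu)^{-1}$ are uniformly bounded and converge strongly as $\mu\to0$. Their products with $B_\mu$ therefore converge in norm to a compact operator.
\end{proof}

\subsection{Blow-up in the energy space}
By Lemma \ref{lem-ren}, the spectrum of $\Ac$ outside the closed disc of radius $2^{s-\sigma}$ consists of isolated eigenvalues of finite multiplicity. Choose $\vartheta\in(2^{s-\sigma},1)$ so that the circle of radius $\vartheta$ contains no spectrum. Note that $\vartheta>\frac14$.

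Let $\Pi_-$ and $\Pi_+$ be the spectral projections for the inside and the outside of this circle, with ranges $X_-$ and $X_+$. The space $X_+$ has finite dimension. By density, $X_-$ has a finite-dimensional complement $\mathcal E\subset C_0^\infty(\R^N)$. Let $\Pi$ be the projection onto $X_-$ along $\mathcal E$.

\begin{proposition}\label{prop-stable}
There is $\rho>0$ such that, for $|\mu|$ small enough, there is a Lipschitz map
\[
\mathsf z:\{h\in X_-:\|h\|_X<\rho\}\to\mathcal E
\]
with the following property. The solution with $u(-1)=e^{iH_\mu}(a_*+h+\mathsf z(h))$ exists in $C([-1,0),X)\cap L^k_{\rm loc}([-1,0),L^p)$, and
\begin{equation}\label{conv}
\big\|\lambda(t)^{\frac4\alpha+\frac ib}u(t,\lambda(t)\,\cdot)-P\big\|_X\to0\qquad\text{as }t\nearrow0.
\end{equation}
\end{proposition}

\begin{proof}
We use the Lyapunov-Perron method. Write $\Phi_\mu(a_*+g)=a_*+\Ac g+\mathcal N_\mu(g)$. By Lemma \ref{lem-ren}, $\|\mathcal N_\mu(0)\|_X\le C|\mu|$. Moreover, the Lipschitz constant of $\mathcal N_\mu$ on a ball around $0$ tends to zero with $|\mu|$ and the radius of the ball.

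For a sequence $(g_n)_{n\ge0}$, put
\[
f_j=\mathcal N_{4^{-j}\mu}(g_j),\qquad g^+=-\sum_{j\ge0}\Ac^{-1-j}\Pi_+f_j.
\]
Consider the system
\[
g_n=\Ac^n(h-\Pi g^+)+\sum_{j<n}\Ac^{n-1-j}\Pi_-f_j-\sum_{j\ge n}\Ac^{n-1-j}\Pi_+f_j,\qquad n\ge0.
\]
The right-hand side is linear in $(h,(f_j))$, and it is bounded for the norm $\sup_n\vartheta^{-n}\|g_n\|_X$. Since $\vartheta>\frac14$, it defines a contraction on a small ball for this norm when $h$ and $\mu$ are small. The fixed point is Lipschitz in $h$ and satisfies
\[
a_*+g_{n+1}=\Phi_{4^{-n}\mu}(a_*+g_n),\qquad g_0=h+(1-\Pi)g^+.
\]
We set $\mathsf z(h)=(1-\Pi)g^+$.

Let $u_n$ solve \eqref{duh} with parameter $4^{-n}\mu$ and $a=a_*+g_n$. Define $u(t)=D^{-n}u_n(16^nt)$ for $t\in16^{-n}I$. These pieces match at the endpoints and form a solution with parameter $\mu$. By \eqref{close}, $\|u_n-U\|_{C(I,X)}\le C\vartheta^n$, which gives \eqref{conv}.
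\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-blup}]
The change of variables
\[
u\mapsto T^{-\frac1\alpha-\frac i{4b}}\,u\big(t/T-1,\ x/T^{1/4}\big)
\]
takes a solution on $[-1,0)$ with parameter $\mu T^{1/2}$ to a solution on $[0,T)$ with parameter $\mu$. It also preserves the form \eqref{SS}. So we may work on $[-1,0)$ and assume that $|\mu|$ is small. Define
\[
\mathcal M=\big\{e^{iH_\mu}\big(a_*+h+\mathsf z(h)\big):\ h\in X_-,\ \|h\|_X<\rho,\ a_*+h\in H^2\big\}.
\]
Up to the unitary map $e^{iH_\mu}$, this is a Lipschitz graph over an open subset of $(a_*+X_-)\cap H^2$. The latter is a closed affine subspace of $H^2$ with the finite-dimensional complement $\mathcal E$.

The set $\mathcal M$ is not empty. Indeed, take $f\in H^2$ close to $a_*$ in $X$, and let $h=\Pi(f-a_*)$. Then $a_*+h\in f+\mathcal E\subset H^2$.

Let $u(-1)\in\mathcal M$. By uniqueness in $L^k_tL^p_x$, the $H^2$ solution coincides with the solution of Proposition \ref{prop-stable} as long as both exist. Put
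\[
w(t)=\lambda^{\frac4\alpha+\frac ib}u(t,\lambda\,\cdot)=P+\eps(t),\qquad\lambda=\lambda(t).
\]
Conservation of energy reads
\begin{equation}\label{ener}
\frac12\|\Delta w\|_{L^2}^2+\frac{\mu\lambda^2}2\|\nabla w\|_{L^2}^2-\frac1p\|w\|_{L^p}^p=\lambda^{4-2s}E_\mu(u(-1)).
\end{equation}
By \eqref{conv}, $w$ is bounded in $\dot H^\sigma$. Interpolation and Sobolev embedding then give
\[
\|\nabla w\|_{L^2}^2\le C\|\Delta w\|_{L^2}^{\frac{2(1-\sigma)}{2-\sigma}},\qquad\|w\|_{L^p}^p\le C\|\Delta w\|_{L^2}^{\frac{p(2\beta-\sigma)}{2-\sigma}}.
\]
Both exponents are smaller than $2$. For the second one, this is equivalent to $\sigma>s$. So \eqref{ener} bounds $\|\Delta w\|_{L^2}$ uniformly. Together with conservation of mass, this shows that the $H^2$ solution exists on all of $[-1,0)$.

By \eqref{conv} and interpolation, $w(t)\to P$ in $L^p$, and $\Delta w(t)\rightharpoonup\Delta P$ in $L^2$. Letting $t\nearrow0$ in \eqref{ener} and using $E_0(P)=0$, we find
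\[
\|\Delta w(t)\|_{L^2}^2\to\frac2p\|P\|_{L^p}^p=\|\Delta P\|_{L^2}^2.
\]
Hence $\eps(t)\to0$ in $\dot H^2$ as well. Finally, $\|\Delta u(t)\|_{L^2}=\lambda^{s-2}\|\Delta w(t)\|_{L^2}$. So the solution blows up at $t=0$ with the stated rate.
\end{proof}

\end{document}
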